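\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cG{\mathcal G}
\newcommand\To{\longrightarrow}
\newcommand\ch{\operatorname{ch}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Sing{\operatorname{Sing}}
\newcommand\rk{\operatorname{rank}}
\newcommand\ord{\operatorname{ord}}

\newtheorem{Main}{Theorem}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Halphen's bound on every threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Halphen's bound for the genus of a smooth curve lying on no surface of low degree, with $\PP^3$ replaced by an arbitrary smooth polarised complex threefold. The bound holds in every degree and every Picard rank, has no error term, and is attained by complete intersections. In large degree it also holds for the arithmetic genus of integral curves with arbitrary singularities.

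The method is to blow up destabilising subbundles of the normal bundle repeatedly. If this process stops it bounds the volume of the threefold. If it does not, it produces a surface of low degree.
\end{abstract}
\maketitle

Let $X$ be a smooth complex projective threefold with an ample divisor $H$. The degree of a curve $C\subset X$ is $H.C$. By a \emph{surface} we mean a prime divisor $S\subset X$, and its degree is $H^2.S$.

Halphen's problem asks how large the genus of a curve of given degree can be if it lies on no surface of degree less than $s$. For $X=\PP^3$ the bound is modelled on complete intersections, and was proved by Gruson--Peskine \cite{GP}; see also \cite{Har}. We show that the same bound holds on any $(X,H)$.

\begin{Main}\label{main}
Let $C\subset X$ be a smooth connected curve of degree $d$ and genus $g$. Suppose $C$ lies on no surface of degree $<s$, where $s$ is a real number with $0<s\le\sqrt{dH^3}$. Then
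\begin{equation}\label{bound}
2g-2-K_X.C\ \le\ \frac{d^2}{s}+\frac{sd}{H^3}\,.
\end{equation}
If $s<\sqrt{dH^3}$ and equality holds, then $C$ lies in the smooth locus of a surface $S$ with
$$
S\ \equiv\ \frac{s}{H^3}\,H\qquad\text{and}\qquad \cO_S(C)\ \equiv\ \frac ds\,H|_S.
$$
\end{Main}

Here $\equiv$ is numerical equivalence. In particular, either $C$ lies on a surface of degree $<\sqrt{dH^3}$ or
$$
2g-2-K_X.C\ \le\ 2\sqrt{d^3/H^3}.
$$

The inequality \eqref{bound} is sharp on every $(X,H)$. For $l\ge k\gg0$ let $C$ be the intersection of general surfaces $S\in|kH|$ and $T\in|lH|$. Any surface $S'\ne S$ containing $C$ satisfies $H.S.S'\ge d=klH^3$, so has degree at least $lH^3$. We may therefore take $s=kH^3$, and then both sides of \eqref{bound} equal $(k+l)d$.

When $H$ generates the N\'eron--Severi group modulo torsion, every surface has degree at least $H^3$. Taking $s=\min\big(H^3,\sqrt{dH^3}\,\big)$ and using $2\sqrt{d^3/H^3}\le d^2/H^3+d$ gives the following.

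\begin{MainCor}\label{cast}
If $H$ generates $\mathrm{NS}(X)/\mathrm{torsion}$, then every smooth connected curve in $X$ satisfies
$$
g\ \le\ \frac{d^2}{2H^3}+\frac{d+K_X.C}2+1.
$$
\end{MainCor}

For Calabi--Yau threefolds this is the inequality of the Castelnuovo bound conjecture \cite{HKQ,LR,LLPZ}, which predicts it for all one dimensional subschemes. For singular curves we prove the following.

\begin{Main}\label{sing}
For each $s>0$ there is a $d_0=d_0(X,H,s)$ such that \eqref{bound} holds for every integral curve $C\subset X$ of degree $d\ge d_0$ and arithmetic genus $g$ which lies on no surface of degree $<s$.
\end{Main}

Sharp bounds of this kind were previously known on special threefolds. For the quadric see de Cataldo \cite{dC}. Bayer--Macr\`i--Toda \cite{BMT} observed that their conjectural Bogomolov--Gieseker inequality bounds the genus of curves. Macr\`i--Schmidt \cite{MS} used it to reprove the Gruson--Peskine theorem and to extend it to certain other threefolds of Picard rank one. The Castelnuovo bound for the quintic was obtained by the same approach in \cite{LR,AFKPS}. But the inequality of \cite{BMT} is false in general \cite{Sc}.

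The unconditional results have error terms. Liu \cite{Liu} found the optimal quadratic term of the Castelnuovo bound for $d\gg0$, and the linear term was improved in \cite{DRS}. Recently Li--Liu--Perry--Zhao \cite{LLPZ} proved a corrected form of the inequality of \cite{BMT}. On Calabi--Yau threefolds of Picard rank one they deduce the bound of Corollary \ref{cast}, for all one dimensional subschemes, up to the additive constant $660\,m^{8/3}H^3$, where $mH$ is very ample. They also give a version for other threefolds of Picard rank one. Our results concern fewer curves, but have no error term, allow any $s$, and make no assumption on $X$.

\subsection*{Blowing up}
The left hand side of \eqref{bound} is the degree $\delta$ of the normal bundle $N$ of $C$. If $N$ is semistable and $\delta>0$, expanding sections of $lH$ in Taylor series along $C$ shows that $H^3\le4d^3/\delta^2$. This way of counting sections goes back at least to Hartshorne \cite{Ha}.

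In general $N$ has a line subbundle of degree $>\delta/2$. It defines a copy of $C$ in the blow up of $X$ along $C$. We blow this up too, and carry on for as long as the new normal bundle has a line subbundle of degree $>\delta/2$. The construction resembles Reid's pagoda \cite{Re}. What makes it work is that we keep the \emph{original} threshold $\delta/2$ at every stage. If the tower stops, counting sections along its last exceptional divisor then gives exactly the inequality $H^3\le4d^3/\delta^2$ of the semistable case.

If the tower is infinite it defines a formal surface along $C$, in which $C$ has positive self-intersection. As in the work of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}, counting sections shows that this surface is algebraic. The same count bounds its degree and gives \eqref{bound}.

\subsection*{Singular curves}
In the setting of Theorem \ref{sing}, projection to $\PP^3$ supplies a surface $S\supset C$ of bounded degree. It remains to bound $\ch_3$ of the rank zero cokernel of $\cO_X(-S)\to I_C$ when $S$ may be very singular. In \cite{To,LR} bounds for rank zero sheaves come from the inequality of \cite{BMT}. We instead pull back by Frobenius, which makes the error terms from the singularities negligible. Frobenius is used to amplify inequalities in this way in \cite{Gi,LLPZ}.

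\subsection*{Plan}
Section \ref{count} counts sections along a surface containing $C$. We build the tower in Section \ref{tower}. Section \ref{finite} treats finite towers, and Section \ref{infinite} treats infinite ones and completes the proof of Theorem \ref{main}. Theorem \ref{sing} is proved in Section \ref{frob}, which depends only on Section \ref{count}. In Appendix \ref{app} we extend \eqref{bound} to codimension two subvarieties in any dimension.

\subsection*{Outlook}
We do not prove the Castelnuovo bound conjecture for reducible or nonreduced curves, or for singular curves of small degree. These cases would be needed to deduce the vanishing of Gopakumar--Vafa invariants.

It would also be interesting to have a version of Theorem \ref{main} for curves in varieties of dimension at least four. There the destabilising subbundle can have rank greater than one, and our tower does not apply.

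\setcounter{tocdepth}{1}
\tableofcontents

\section{Counting sections}\label{count}
Throughout, $C\subset X$ is an integral curve of degree $d$ and arithmetic genus $g$. We set
$$
\kappa:=H^3,\qquad \delta:=2g-2-K_X.C,\qquad \rho:=\sqrt{d^3/\kappa}.
$$
By Riemann--Roch, $\delta=-2\ch_3(\cO_C)$. The function
$$
\varphi(x)\ :=\ x+\frac{\rho^2}x
$$
is strictly increasing on $[\rho,\infty)$, with $\varphi(\rho)=2\rho$. The condition $s\le\sqrt{d\kappa}$ says that $d^2/s\ge\rho$, and \eqref{bound} says that
\begin{equation}\label{phi}
\delta\ \le\ \varphi(d^2/s).
\end{equation}

Write $x_+:=\max(x,0)$. For fixed $a,b>0$, comparison with integrals gives
\begin{equation}\label{sums}
\sum_{i\ge0}(x-ia)_+=\frac{x^2}{2a}+O(x),\qquad
\sum_{i,j\ge0}(x-ia-jb)_+=\frac{x^3}{6ab}+O(x^2)
\end{equation}
as $x\to\infty$.

Let $W$ be either a line bundle on an integral projective curve or a semistable bundle on a smooth one, and let $\mu$ be its slope. Then
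\begin{equation}\label{h0}
h^0(W)\ \le\ \rk(W)\,(\mu+1)_+.
\end{equation}
Indeed there are no sections when $\mu<0$, and twisting down by a smooth point lowers $h^0$ by at most $\rk(W)$.

\begin{Def}\label{pos}
Fix $a>0$. A surface $S\supset C$ is \emph{$a$-positive along $C$} if, for every line bundle $L$ on $X$, the restriction map $H^0(X,L)\to H^0(S,L|_S)$ has rank at most
$$
\sum_{i\ge0}(L.C+1-ia)_+.
$$
\end{Def}

The model is a smooth surface on which $C^2=a$. The two halves of \eqref{bound} will come from the two inequalities of the next lemma.

\begin{Lem}\label{surf}
Suppose $S$ is $a$-positive along $C$, and set $b:=S.C$. Then
\begin{equation}\label{two}
H^2.S\ \le\ \frac{d^2}a\qquad\text{and}\qquad ab\ \le\ \rho^2.
\end{equation}
If both are equalities then $S\equiv\frac bdH$.
\end{Lem}

\begin{proof}
For $L=lH$ with $l\gg0$ the restriction map is onto, so has rank $\frac12l^2H^2.S+O(l)$. By \eqref{sums} this gives the first inequality.

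For the second we may assume $b>0$. Applying Definition \ref{pos} to $L=lH-jS$ for $0\le j<J$ gives
\begin{equation}\label{partial}
h^0(lH)-h^0(lH-JS)\ \le\ \sum_{j=0}^{J-1}\,\sum_{i\ge0}(ld+1-ia-jb)_+.
\end{equation}
Let $J\to\infty$ and then $l\to\infty$. By \eqref{sums} we get $\kappa\le d^3/ab$, as required.

Now suppose both are equalities. Fix a rational number $0<x<d/b$ and take $J=xl$, with $l$ large and divisible. By \eqref{sums} the right hand side of \eqref{partial} is
$$
\frac{d^3-(d-xb)^3}{6ab}\,l^3+O(l^2).
$$
Since $\kappa=d^3/ab$ this is less than $h^0(lH)$, so $H-xS$ is $\Q$-effective. Thus $D:=H-\frac dbS$ is pseudoeffective, and $D.H^2=\kappa-d^3/ab=0$.

Given an ample $A$, choose $c$ with $cH-A$ ample. Then $0\le D.A.H\le c\,D.H^2=0$. Ample classes span $\mathrm{NS}(X)_\Q$, and the pairing $(D,A)\mapsto D.A.H$ is nondegenerate by the Hodge index theorem. Therefore $D\equiv0$.
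\end{proof}

\section{The tower}\label{tower}
Until the end of Section \ref{infinite} we assume that $C$ is smooth and that $\delta>0$.

Set $X_0:=X$ and $C_0:=C$. Suppose we have constructed a smooth threefold $X_k\to X$ and a curve $C_k\subset X_k$ which maps isomorphically to $C$. We use this isomorphism to identify bundles on $C_k$ with bundles on $C$. Let $N_k$ be the normal bundle of $C_k$. Let $X_{k+1}$ be the blow up of $X_k$ along $C_k$, with exceptional divisor $E_{k+1}=\PP(N_k)$, the bundle of lines in $N_k$.
\begin{itemize}
\item If $N_k$ has a line subbundle $A_{k+1}$ of degree $a_{k+1}>\delta/2$, we set $C_{k+1}:=\PP(A_{k+1})\subset E_{k+1}$ and continue.
\item Otherwise we say that the tower \emph{stops at $k$}.
\end{itemize}
Write $\sigma_k:=a_1+\dots+a_k$, with $\sigma_0=0$.

\begin{Lem}\label{degs}
Suppose $C_k$ is defined, with $k\ge1$. Then
\begin{enumerate}
\item[(i)] $\cO(E_k)|_{C_k}\cong A_k$ and $\deg N_k=\delta-\sigma_k$,
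\item[(ii)] the self-intersection of $C_k$ in $E_k$ is $\delta-\sigma_k-a_k<0$,
\item[(iii)] $a_1\ge a_2\ge\dots\ge a_k$, and
\item[(iv)] for $i<k$, the strict transform of $E_i$ in $X_k$ does not contain $C_k$.
\end{enumerate}
\end{Lem}

\begin{proof}
The bundle $\cO(E_k)|_{E_k}$ is the tautological line bundle of $\PP(N_{k-1})$, so it restricts to $A_k$ on $C_k$. The normal bundle of $C_k$ in $E_k$ is $T_k:=A_k^*\otimes(N_{k-1}/A_k)$. We therefore have an exact sequence
$$
0\To T_k\To N_k\To A_k\To0.
$$
Thus $\deg N_k=\deg N_{k-1}-a_k$, which gives (i) by induction. It follows that $\deg T_k=\delta-\sigma_k-a_k$. This is negative because $\sigma_k\ge a_k>\delta/2$, proving (ii).

For $1\le i<k$ the subbundle $A_{i+1}\subset N_i$ has positive degree, so it is not $T_i$. Its map to $A_i$ is therefore nonzero, which gives (iii).

The strict transform of $E_i$ in $X_{i+1}$ meets $E_{i+1}$ in $\PP(T_i)$, so it does not contain $C_{i+1}$. Since $C_k$ maps onto $C_{i+1}$, this gives (iv).
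\end{proof}

For $1\le i\le k$ let $\overline E_i$ and $E_i'$ be the total and strict transforms of $E_i$ in $X_k$. By (iv), the only exceptional divisor in $X_i$ which contains $C_i$ is the smooth surface $E_i$. Hence
\begin{equation}\label{total}
\overline E_i\ =\ E_i'+E_{i+1}'+\dots+E_k'.
\end{equation}
By (i), the bundle $\cO(\overline E_i)$ restricts to $A_i$ on $C_k$ whenever $C_k$ is defined.

Let $f$ be a nonzero section of a line bundle on $X$, with divisor $D$. Let $D_i\subset X_i$ be the strict transform of $D$, and let $m_i=m_i(f)$ be the multiplicity of $D_{i-1}$ at the generic point of $C_{i-1}$. The pullback of $D$ to $X_k$ is
\begin{equation}\label{pull}
D_k+m_1\overline E_1+\dots+m_k\overline E_k.
\end{equation}
Over the generic point of $C$, each step of the tower blows up a closed point of a regular surface. This does not increase multiplicities, so
\begin{equation}\label{decr}
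m_1\ \ge\ m_2\ \ge\ \cdots\ \ge\ 0.
\end{equation}
By \eqref{total} and \eqref{pull} the valuation $v_k:=\ord_{E_k}$ is given by
\begin{equation}\label{vk}
v_k(f)\ =\ m_1+\dots+m_k.
\end{equation}
The same definitions, and \eqref{decr} and \eqref{vk}, apply to nonzero elements of the local ring $\cO_{X,C}$.

\section{Finite towers bound the volume}\label{finite}
We now count sections of $lH$ by their order of vanishing along $E_{k+1}$.

\begin{Prop}\label{vol}
Suppose $C_k$ is defined, with $k\ge0$. Let $\alpha\ge\beta$ be the Harder--Narasimhan slopes of the rank two bundle
$$
V\ :=\ N_k\otimes B,\qquad\text{where }B:=A_1\otimes\dots\otimes A_k,
$$
so that $\alpha=\beta$ when $V$ is semistable. Then $\alpha+\beta=\delta+\sigma_k$, and if $\beta>0$ then
$$
\alpha\beta\ \le\ (k+1)\rho^2.
$$
\end{Prop}

\begin{proof}
By Lemma \ref{degs}(i), $\deg V=(\delta-\sigma_k)+2\sigma_k$, which is the first claim.

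Set $n:=k+1$ and work on $X_n$. Filter $H^0(X,lH)$ by the subspaces $F^u:=\{f\colon v_n(f)\ge u\}$. Write $u=nm+t$ with $m\ge0$ and $0\le t\le k$, and consider the divisor
$$
Z\ :=\ m\big(\overline E_1+\dots+\overline E_n\big)+tE_n.
$$
By \eqref{total} its coefficient along $E_i'$ is $im$ for $i<n$, and its coefficient along $E_n$ is $u$.

If $0\ne f\in F^u$, then \eqref{decr} and \eqref{vk} give
$$
v_i(f)\ \ge\ \frac in\,v_n(f)\ \ge\ im\qquad\text{for all }i\le n.
$$
So $f$ defines a section of $lH-Z$ on $X_n$. This section vanishes on $E_n$ if and only if $f\in F^{u+1}$. Restricting to $E_n=\PP(N_k)$ and pushing down to $C$, we find that $F^u/F^{u+1}$ injects into the space of sections of
\begin{equation}\label{piece}
\Sym^{m+t}N_k^*\otimes B^{-m}\otimes\cO_C(lH)\ \cong\ \Sym^{m+t}V^*\otimes B^{t}\otimes\cO_C(lH).
\end{equation}

If $V$ is unstable then $\Sym^eV^*$ is filtered by line bundles of degrees $-i\alpha-j\beta$, where $i+j=e$. If $V$ is semistable then, as we are in characteristic zero, $\Sym^eV^*$ is semistable of rank $e+1$ and slope $-e\alpha$. In both cases \eqref{h0} bounds $h^0$ of \eqref{piece} by
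$$
\sum_{i+j=m+t}(ld+k\sigma_k+1-i\alpha-j\beta)_+.
$$
Summing over $m$ and over the $k+1$ values of $t$, and using \eqref{sums}, we obtain
$$
h^0(X,lH)\ \le\ (k+1)\,\frac{d^3}{6\alpha\beta}\,l^3+O(l^2).
$$
Letting $l\to\infty$ with $k$ fixed gives $\kappa\le(k+1)d^3/\alpha\beta$.
\end{proof}

The factor $k+1$ is exactly compensated by the growth of $\sigma_k$.

\begin{Prop}\label{stops}
If the tower stops then $\delta\le2\rho$.
\end{Prop}

\begin{proof}
Suppose it stops at $k$. Then $N_k$ has slope $(\delta-\sigma_k)/2\le\delta/2$, and its line subbundles have degree $\le\delta/2$. In the notation of Proposition \ref{vol} this gives $\alpha\le\sigma_k+\delta/2$, and so $\beta\ge\delta/2>0$.

Thus $\alpha$ and $\beta$ lie in the interval $[\delta/2,\ \sigma_k+\delta/2]$ and have the same sum as its endpoints. Since $\sigma_k\ge k\delta/2$ we deduce that
$$
\alpha\beta\ \ge\ \frac\delta2\Big(\sigma_k+\frac\delta2\Big)\ \ge\ (k+1)\frac{\delta^2}4\,.
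$$
Proposition \ref{vol} now gives $\delta^2\le4\rho^2$.
\end{proof}

\section{Infinite towers are surfaces}\label{infinite}
Suppose now that the tower never stops. By Lemma \ref{degs}(iii) the integers $a_k>\delta/2$ are eventually constant. We denote their limit by
$$
a\ >\ \delta/2.
$$

\begin{Lem}\label{product}
We have $\delta\le\varphi(a)$. If equality holds then $a_k=a$ for all $k$.
\end{Lem}

\begin{proof}
If $\delta\le a$ the inequality is strict, so assume $\delta>a$. Choose $k$ with $a_{k+1}=a$. The subbundle $A_{k+1}$ destabilises $N_k$, so in Proposition \ref{vol} we have $\alpha=\sigma_{k+1}$ and $\beta=\delta-a>0$. Hence
$$
(k+1)\,a\,(\delta-a)\ \le\ \sigma_{k+1}(\delta-a)\ \le\ (k+1)\rho^2.
$$
This gives $\delta\le a+\rho^2/a$. Equality forces $\sigma_{k+1}=(k+1)a$, and so $a_1=a$.
\end{proof}

For nonzero $f$ define
$$
v(f)\ :=\ \lim_{k\to\infty}v_k(f)\ =\ \sum_{i\ge1}m_i(f)\ \in\ \Z_{\ge0}\cup\{\infty\},
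$$
and set $v(0):=\infty$. Since each $v_k$ is a valuation,
\begin{equation}\label{val}
v(ff')=v(f)+v(f')\qquad\text{and}\qquad v(f+f')\ge\min\big(v(f),v(f')\big).
\end{equation}

\begin{Prop}\label{leaf}
There is a surface $S\supset C$ such that $v(f)=\infty$ if and only if $f$ vanishes on $S$. It is $a$-positive along $C$.
\end{Prop}

\begin{proof}
Fix a line bundle $L$ on $X$ and filter $H^0(X,L)$ by the subspaces $G^i:=\{f\colon v(f)\ge i\}$. Fix $i\ge0$, choose $k>i$, and take $0\ne f\in G^i$. By \eqref{decr} there are two possibilities. Either $m_k\ge1$, in which case $v(f)\ge v_k(f)\ge k>i$. Or $m_j=0$ for all $j\ge k$, in which case $v_k(f)=v(f)$.

In both cases $v_k(f)\ge i$, so $f$ defines a section of $L(-iE_k)$ on $X_k$. If $v(f)>i$ then $v_k(f)>i$, so this section vanishes on $E_k\supset C_k$. If $v(f)=i$ then its divisor is supported on $D_k$ and the $E_j'$ with $j<k$. None of these contains $C_k$, by $m_{k+1}=0$ and Lemma \ref{degs}(iv).

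Thus restriction to $C_k$ embeds $G^i/G^{i+1}$ in the sections of a line bundle of degree $L.C-ia_k\le L.C-ia$. By \eqref{h0},
\begin{equation}\label{few}
\dim\frac{H^0(X,L)}{\{f\colon v(f)=\infty\}}\ \le\ \sum_{i\ge0}(L.C+1-ia)_+.
\end{equation}

By \eqref{val} the elements with $v=\infty$ form a prime ideal $\mathfrak p$ of the two dimensional regular local ring $\cO_{X,C}$. It is nonzero, since otherwise \eqref{few} would give $h^0(lH)=O(l^2)$. It is not maximal, since an element of the maximal ideal whose differential does not annihilate $A_1$ has $m_1=1$ and $m_2=0$. So $\mathfrak p$ is the ideal of a surface $S\supset C$, and \eqref{few} says that $S$ is $a$-positive along $C$.
\end{proof}

The next lemma is needed only for the case of equality. Let $m_i$ be the multiplicities \eqref{decr} of the equation of $S$. Their sum is infinite, so they are eventually equal to some $m\ge1$.

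\begin{Lem}\label{SC}
We have $S.C\ \ge\ m(\delta-a)+\sum_{i\ge1}(m_i-m)a_i$.
\end{Lem}

\begin{proof}
Choose $k$ with $m_k=m$ and $a_k=a$, and let $S_k\subset X_k$ be the strict transform of $S$. The effective divisor $S_k|_{E_k}$ has degree $m_k=m$ on the fibres of $E_k\to C$. It contains $C_k$ with multiplicity at least $m_{k+1}=m$. So it is the sum of $mC_k$ and some fibres. Intersecting with $C_k$, and using \eqref{pull} and Lemma \ref{degs}(ii), gives
\[
S.C-\sum_{i=1}^km_ia_i\ =\ S_k.C_k\ \ge\ m(\delta-\sigma_k-a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\delta\le2\rho$ then \eqref{phi} holds, and it is strict when $s<\sqrt{d\kappa}$. So assume $\delta>2\rho$. By Proposition \ref{stops} the tower is infinite, and $a>\delta/2>\rho$.

Let $S$ be the surface of Proposition \ref{leaf}. By hypothesis and Lemma \ref{surf},
$$
s\ \le\ H^2.S\ \le\ d^2/a.
$$
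Thus $\rho<a\le d^2/s$, and Lemma \ref{product} gives
$$
\delta\ \le\ \varphi(a)\ \le\ \varphi(d^2/s).
$$
This proves \eqref{bound}.\medskip

Suppose equality holds. Then $a=d^2/s$, $\,H^2.S=s$ and $\delta-a=\rho^2/a>0$. By Lemma \ref{product} we also have $a_1=a$. Lemmas \ref{SC} and \ref{surf} give
$$
m(\delta-a)+\sum_{i\ge1}(m_i-m)a_i\ \le\ S.C\ \le\ \frac{\rho^2}a\ =\ \delta-a.
$$
Therefore every $m_i=1$ and $S.C=\delta-a=sd/\kappa$. Both inequalities in \eqref{two} are now equalities, so $S\equiv\frac s\kappa H$.

Since $m_1=m_2=1$, the differential of the equation of $S$ is a nonzero map $N_0\to\cO_C(S)$ which annihilates $A_1$. The induced map $N_0/A_1\to\cO_C(S)$ is between line bundles of the same degree $\delta-a$, so it is an isomorphism. Thus $S$ is smooth along $C$, and $C$ is a Cartier divisor on $S$ with normal bundle $A_1$.

In particular $C^2=d^2/s$. The class $C-\frac dsH|_S$ then has square zero and is orthogonal to $H|_S$. By the Hodge index theorem on a resolution of $S$ it is numerically trivial.
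\end{proof}

\section{Singular curves}\label{frob}
Now let $C$ be any integral curve, and let $S\supset C$ be a surface with $C\not\subset\Sing S$. We do not assume that $S$ is normal.

Choose a resolution $\pi\colon Y\to S$. Let $F_i\subset Y$ be the curves it contracts, and let $\widehat C$ be the strict transform of $C$. Following Mumford \cite{Mu} there is a unique $\Q$-divisor
$$
C^*\ =\ \widehat C+\sum e_iF_i\qquad\text{with }C^*.F_i=0\text{ for all }i.
$$
It is effective. We set
$$
a\ :=\ (C^*)^2\ =\ C^*.\widehat C\qquad\text{and}\qquad D_n\ :=\ \lceil nC^*\rceil.
$$
The intersection matrix of the $F_i$ is negative definite. So a $\Q$-divisor orthogonal to the $F_i$ is effective as soon as its non-exceptional part is, and the same holds over any open subset of $S$. In particular,
\begin{equation}\label{neg}
\parbox{0.82\textwidth}{a section of the pullback of a line bundle from $S$, defined over an open subset of $S$ and vanishing to order $\ge n$ along $\widehat C$, vanishes on $D_n$.}
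\end{equation}

\begin{Lem}\label{mum}
If $a>0$ then $S$ is $a$-positive along $C$.
\end{Lem}

\begin{proof}
Filter $H^0(Y,\pi^*L)\supseteq H^0(S,L|_S)$ by the order of vanishing along $\widehat C$. By \eqref{neg} the $i$th graded piece injects into the sections of $\pi^*L(-D_i)|_{\widehat C}$. Since $D_i-iC^*$ is effective and exceptional, this line bundle has degree at most $L.C-ia$. Now apply \eqref{h0}.
\end{proof}

When $S$ is smooth, adjunction gives $\delta=a+S.C$. We show that singularities can only lower the left hand side. The proof uses the smoothness of $X$ in an essential way.

\begin{Prop}\label{adj}
We have $\delta\le a+S.C$.
\end{Prop}

\begin{proof}
Spread out $X,S,C,\pi,\widehat C$ and the $F_i$ over a finitely generated $\Z$-algebra, and pass to the geometric fibre over a general closed point. This preserves smoothness, integrality, the description of the contracted curves, the condition $C\not\subset\Sing S$, and all of the numbers involved. So we may work over an algebraically closed field of characteristic $p>0$.

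Let $Z_n\subset S$ be the subscheme without embedded points, supported on $C$, which is defined generically by the $n$th power of the maximal ideal of the discrete valuation ring $\cO_{S,C}$.\medskip

\textbf{Step 1.} We claim that
\begin{equation}\label{Zn}
\chi(\cO_{Z_n})\ \ge\ -\tfrac12an^2-O(n).
\end{equation}
By \eqref{neg} the map $\cO_S\to\pi_*\cO_{D_n}$ has image $\cO_{Z_n}$. The divisors $D_n-nC^*$ are exceptional and take only finitely many values, so
$$
\chi(\pi_*\cO_{D_n})\ \ge\ \chi(\cO_{D_n})\ =\ -\tfrac12D_n.(D_n+K_Y)\ =\ -\tfrac12an^2+O(n).
$$
It therefore suffices to show that $\pi_*\cO_{D_n}/\cO_{Z_n}$ has length $O(n)$. Set $Q:=\pi_*\cO_Y/\cO_S$. The ideal $I_C^n$ annihilates $\pi_*\cO_{D_n}$, so the exact sequence
$$
\pi_*\cO_Y\To\pi_*\cO_{D_n}\To R^1\pi_*\cO_Y(-D_n)
$$
bounds this length by the sum of the lengths of $Q/I_C^nQ$ and $R^1\pi_*\cO_Y(-D_n)$.

The first is $O(n)$, because the support of $Q$ has dimension at most one and meets $C$ in a finite set.

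The second is bounded. To see this, recall that in any characteristic $R^1\pi_*M=0$ for a line bundle $M$ with $(M-K_Y).F_i\ge0$ for all $i$ \cite[Theorem 10.4]{Ko}. The numbers $D_n.F_i$ are bounded. So there is a single effective exceptional divisor $G$ such that $R^1\pi_*\cO_Y(-D_n-G)=0$ for all $n$. Then $R^1\pi_*\cO_Y(-D_n)$ has length $h^1(\cO_G(-D_n))$. This is bounded because $\cO_G(-D_n)$ is filtered by a fixed number of line bundles of bounded degree on the curves $F_i$. This proves \eqref{Zn}.\medskip

\textbf{Step 2.} Let $q$ be a power of $p$, and let $\cG=\cO_X/I_C^{[q]}$ be the pullback of $\cO_C$ by the corresponding power of the absolute Frobenius of $X$. Frobenius is flat since $X$ is smooth, so $\cG$ has projective dimension two, like $\cO_C$. Hence $\cG$ is pure of dimension one. The pullback multiplies $\ch_i$ by $q^i$, so by Riemann--Roch
\begin{equation}\label{chiG}
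\chi(\cG)\ =\ -\tfrac12\delta q^3+O(q^2).
\end{equation}

Choose generators $x,y$ of the maximal ideal of $R:=\cO_{X,C}$ such that $y$ is an equation of $S$. The generic stalk of $\cG$ is $R/(x^q,y^q)$. Let $\cG_j\subset\cG$ be the subsheaf of sections whose generic germ is a multiple of $y^j$. By purity,
$$
\cG\ =\ \cG_0\ \supset\ \cG_1\ \supset\ \cdots\ \supset\ \cG_q\ =\ 0.
$$
Each quotient $\cG_j/\cG_{j+1}$ is pure, with generic stalk $R/(x^q,y)$.

The $j$th power of the equation of $S$ defines a generically surjective map $\cO_X(-jS)\to\cG_j/\cG_{j+1}$. Its image is pure, so it is $\cO_{Z_q}(-jS)$, and its cokernel has finite length. Using \eqref{Zn} we find
$$
\chi(\cG)\ \ge\ \sum_{j=0}^{q-1}\big(\chi(\cO_{Z_q})-jq\,S.C\big)\ \ge\ -\tfrac12(a+S.C)\,q^3-O(q^2).
$$
Comparing with \eqref{chiG} as $q\to\infty$ gives the result.
\end{proof}

To find $S$ we use the Gruson--Peskine theorem, in the form for integral curves given in \cite{MS}. If an integral curve in $\PP^3$ of degree $e>k(k-1)$ lies on no surface of degree $<k$, then its arithmetic genus is at most
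\begin{equation}\label{GP}
\frac{e^2}{2k}+\frac{e(k-4)}2+1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sing}]
All implied constants will depend only on $X,H$ and $s$. We may assume that $\delta>d^2/s$. Since $K_X.C=O(d)$, this gives $g\ge d^2/2s-O(d)$.

Fix $r$ such that $rH$ is very ample, and an integer $k>r^2s$. Four general sections of $rH$ define a finite map $X\to\PP^3$ which is birational on $C$. The image of $C$ has degree $rd$ and arithmetic genus at least $g$. For $d\gg0$ this exceeds \eqref{GP}, so the image lies on a surface of degree $<k$. Therefore $C$ lies on a surface $S\subset X$ of degree $<kr\kappa$.

Surfaces of bounded degree fall into finitely many numerical classes. Hence $b:=S.C=O(d)$. For the same reason the intersection of $S$ with a general member of $|rH|$ is an integral curve of bounded arithmetic genus. If $C\subset\Sing S$ then this curve has at least $rd$ singular points. So $C\not\subset\Sing S$ for $d\gg0$.

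Proposition \ref{adj} now gives $a\ge\delta-b>d^2/s-O(d)$, which exceeds $\rho$ for $d\gg0$. By Lemmas \ref{mum} and \ref{surf},
$$
a\ \le\ \frac{d^2}{H^2.S}\ \le\ \frac{d^2}s\qquad\text{and}\qquad b\ \le\ \frac{\rho^2}a\,.
$$
Using Proposition \ref{adj} once more, $\delta\le a+b\le\varphi(a)\le\varphi(d^2/s)$.
\end{proof}

\appendix
\section{Codimension two}\label{app}
Since Theorem \ref{main} makes no assumption on the threefold, we can apply it to complete intersections of very high degree. This gives a bound in every dimension. Here the degree of a subvariety $Z$ is $H^{\dim Z}.Z$.

\begin{Thm}
Let $(X,H)$ be a smooth polarised complex projective variety of dimension $n\ge3$. Let $Y\subset X$ be a smooth connected subvariety of codimension two and degree $d$. Suppose $Y$ lies on no prime divisor of degree $<s$, where $0<s\le\sqrt{dH^n}$. Then
$$
c_1(N_{Y/X}).H^{n-3}\ \le\ \frac{d^2}s+\frac{sd}{H^n}\,.
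$$
\end{Thm}

\begin{proof}
We use induction on $n$, the case $n=3$ being Theorem \ref{main}. For $n\ge4$ take a general $X'\in|MH|$ with $M\gg0$. Then $X'$ and $Y':=Y\cap X'$ are smooth and connected. Passing from $(X,Y)$ to $(X',Y')$ multiplies $d$, $H^n$ and the left hand side by $M$. So it is enough to show that $Y'$ lies on no effective divisor $D'\subset X'$ of degree $<Ms$.

Suppose it does. By the Lefschetz theorem $\cO_{X'}(D')$ is the restriction of a line bundle $L$ on $X$. It satisfies
$$
L.H^{n-1}\ <\ s\qquad\text{and}\qquad L.A.H^{n-2}\ \ge\ 0\ \text{ for all ample }A.
$$
If $A$ and $cH-A$ are both ample, it follows that $0\le L.A.H^{n-2}\le cs$. By the Hodge index theorem this confines $L$ to finitely many numerical classes, and so to a bounded family which does not depend on $M$.

For $M\gg0$ we therefore have $H^1(X,L(-MH))=0$ and $H^0(Y,L(-MH)|_Y)=0$. By the first vanishing, the equation of $D'$ extends to a nonzero section of $L$. By the second, this section vanishes on $Y$. Some component of its divisor then contains $Y$ and has degree $<s$, a contradiction.
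\end{proof}

\end{document}
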